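\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate,a4wide,hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem*{Conj}{Rank Rigidity Conjecture}
\newtheorem*{Angle}{Constant Angle Theorem}
\newtheorem*{Count}{Counting Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\FF}{\mathcal F}
\newcommand{\bd}{\partial_\infty}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cat}{\textup{CAT(0)}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dist}{dist}

\begin{document}
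\title{Rank rigidity for Euclidean polyhedral complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Rank Rigidity Conjecture for piecewise Euclidean CAT(0) complexes of every dimension. If a group acts properly and cocompactly on such a complex $X$, and $X$ is geodesically complete, then $X$ is a product or a Euclidean building, or the group contains a rank one isometry. We also show that the group satisfies the duality condition. An example shows that, in contrast with cube complexes, the absence of a fixed point at infinity is not a sufficient hypothesis.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Rank one isometries and the conjecture}

A hyperbolic isometry of a complete \cat{} space has \textbf{rank one} if its axes bound no flat half-plane. It is \textbf{contracting} if the balls missing some axis have uniformly bounded projections to that axis. In proper spaces the two notions agree \cite{BF}. One such isometry makes a group behave in many ways like a hyperbolic group. Among cocompact discrete groups acting on Hadamard manifolds, only those acting on products or on higher rank symmetric spaces fail to contain one \cite{Bal85,BS}. Ballmann and Buyalo \cite{BBu} predict that singular spaces add just one family of exceptions.

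\begin{Conj}
Suppose that an infinite group acts properly and cocompactly on a locally compact, geodesically complete \cat{} space $X$. If the group has no rank one element, then $X$ is a product, a higher rank symmetric space, or a Euclidean building of dimension at least $2$.
\end{Conj}

Ballmann and Brin proved this for $2$-dimensional complexes \cite{BB95}, and they classified the $3$-dimensional Euclidean complexes of higher rank \cite{BB00}. Caprace and Fujiwara treated buildings \cite{CF}, and Caprace and Sageev settled the case of cube complexes \cite{CS}. More recently, following work of Ricks \cite{Ric}, Stadler proved the conjecture for spaces without $3$-flats \cite{Sta3}. He also proved it when every geodesic lies in an $n$-flat, $n\geq2$, and some periodic $n$-flat bounds no flat half-space \cite{Sta1,Sta2}. A weak form of rank rigidity is studied in \cite{DSZ}.

A \textbf{Euclidean complex} is a complex made of convex Euclidean polytopes of finitely many shapes, glued by isometries of faces. Our main theorem settles the conjecture for all of them. It makes no assumption on the dimension, the shapes of the cells or the flats.

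\begin{thmintro}[Rank Rigidity for Euclidean complexes]\label{A}
Let $X$ be an unbounded, locally finite, geodesically complete \cat{} Euclidean complex. Let $G\leq\Aut(X)$ be a closed unimodular subgroup acting cocompactly, for instance a discrete cocompact group. Then $X$ is a product of two unbounded spaces, or $X$ is a Euclidean building of dimension at least $2$, or $G$ contains a rank one isometry.
\end{thmintro}

For cube complexes and discrete groups this is \cite[Corollary~B]{CS}. We do not prove the conjecture for arbitrary \cat{} spaces: each step below uses the polyhedral structure.

\subsection{Proof ingredients}

A general Euclidean complex has no hyperplanes, so we work at infinity. The first step is the following.

\begin{Angle}
Let $X$ and $G$ be as in Theorem~\ref{A}, and let $M\subseteq\bd X$ be non-empty, closed and $G$-invariant. For every geodesic line $c$, the angle $\min_{\xi\in M}\angle_{c(t)}(c(\infty),\xi)$ is independent of $t$.
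\end{Angle}

This angle never decreases. In a manifold it is constant by recurrence for the Liouville measure (compare \cite{EH}), and Ballmann and Brin constructed such a measure on polyhedra \cite{BB95}. But that measure ignores the geodesics through cells of codimension at least $2$, and the angle might jump there. We exclude jumps by computing a weighted flux through the lower-dimensional cells. Its sign is given by a Counting Lemma for links, which extends the theorem of de Bruijn and Erd\H os that a finite linear space has at least as many lines as points \cite{dBE}.

If no link of positive dimension has diameter greater than $\pi$, then $X$ is a building by a theorem of Charney and Lytchak. Otherwise some cell $\tau$ has such a link, and there are two cases.
\begin{itemize}
\item If $G$ is not minimal on $\bd X$, the link of $\tau$ persists as a join factor along certain rays, and this splits $X$.
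\item If $G$ is minimal and has no rank one element, we find a flat crossing two translates of $\tau$ along hyperplanes at an angle close to $\pi/4$. This is impossible in a locally finite complex.
\end{itemize}

The decomposition of a link into equidistant classes generated by antipodes is due to Lytchak \cite{Lyt}, and Stadler carried it over to boundaries \cite{Sta2}. The first case is close in spirit to \cite{Sta2} and to Lenze's work on affine maps \cite{Len}, but we give a direct proof.

\subsection{Duality and closing}

Two points $\xi,\eta\in\bd X$ are \textbf{dual} if $g_nx\to\xi$ and $g_n^{-1}x\to\eta$ for some sequence $g_n\in G$. The \textbf{duality condition} asks that the two ends of every line be dual. Whether it holds for proper cocompact actions is one of the problems raised by Ballmann; see \cite{OR}.

\begin{corintro}\label{B}
Let $X$ and $G$ be as in Theorem~\ref{A}. Then $G$ satisfies the duality condition. If the Tits boundary of $X$ has diameter greater than $\pi$, then $G$ contains a rank one isometry. Otherwise $X$ is a product or a Euclidean building.
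\end{corintro}

\subsection{Lattices}

\begin{corintro}\label{C}
Let $X$ be as in Theorem~\ref{A}, with $\Aut(X)$ cocompact. If $X$ is neither a product, nor a tree, nor a Euclidean building, then every lattice of $\Aut(X)$, uniform or not, contains a rank one isometry.
\end{corintro}

\subsection{Improper actions}

For cube complexes, \cite[Theorem~A]{CS} needs no properness. It suffices that the group fix no point of $X\cup\bd X$, provided one passes to an invariant convex subcomplex. One would like the same statement for Euclidean complexes, with buildings as a third alternative. It is false already in dimension $2$.

\begin{thmintro}\label{D}
There is a geodesically complete \cat{} complex $X$ of equilateral triangles, not locally finite, and a group $G$ acting transitively on its triangles, with the following properties. The group fixes no point of $\bd X$, preserves no proper non-empty closed convex subset, and contains no contracting isometry. The space $X$ is neither a product nor a Euclidean building.
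\end{thmintro}

Section~\ref{sec:prel} fixes notation and quotes the results we use. The Counting Lemma is proved in Section~\ref{sec:count}; only its statement is needed later. Section~\ref{sec:angle} proves the Constant Angle Theorem. Sections~\ref{sec:split} and~\ref{sec:min} treat the two cases above and are independent of each other. Section~\ref{sec:final} contains the proofs of the results just stated.

\section{Preliminaries}\label{sec:prel}

Until Section~\ref{sec:final}, $X$ and $G$ are as in Theorem~\ref{A}. We subdivide barycentrically, so that cells are simplices. They are convex in $X$. Our general reference is \cite{BH}.

\subsection{Links}

A point $x$ of an open cell $\tau$ has a neighbourhood isometric to a neighbourhood of the origin in $T_\tau\times C(\Lk\tau)$. Here $T_\tau$ is the tangent space of $\tau$ and $C$ denotes the Euclidean cone. So the space of directions $\Sigma_x$ is the join $S(T_\tau)*\Lk\tau$. We write its points as $a+\rho e$, with $a\in T_\tau$, $\rho\geq0$ and $e\in\Lk\tau$. Spherical complexes have the analogous local structure.

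A \textbf{link} is a finite piecewise spherical CAT(1) complex in which local geodesics extend and every point has an antipode. Its length metric $d$ may be infinite, and $\angle=\min(d,\pi)$. Two points are \textbf{antipodal} if $d\geq\pi$, and \textbf{far} if $d>\pi$. A \textbf{triple} consists of three pairwise antipodal points. A link is \textbf{wide} if it has positive dimension and contains a far pair. We use the following standard facts.

\begin{enumerate}[(L1)]
\item If $w,v$ are antipodal, then every $w'$ near $w$, or in its component, has an antipode $v'$ with $d(v,v')\leq d(w,w')$. If $d(w,v)=\pi$, one can arrange $d(w',v')=\pi$. (Prolong or shorten a geodesic from $w'$ to $v$.)
\item Two geodesics of length $\pi$ with the same ends make the same angle at both ends, and they span a spherical lune if this angle is less than $\pi$ \cite[Lemma~2.5]{BB99}. Hence a link is a suspension if some point has a unique antipode.
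\item Antipodal directions at a point of an open cell have opposite tangential components. Hence the members of a triple are normal to the cell.
\item The angle between two flat strips along a segment of $X$ is constant along the segment. Indeed, locally they are half-planes in a cone with a common boundary line.
\end{enumerate}

A geodesic of $X$ \textbf{crosses $\tau$ widely} if, at some point of $\tau$, its two directions have non-zero normal components that are far in $\Lk\tau$. Nearby geodesics then do the same, because a geodesic of $C(\Lk\tau)$ between far directions passes through the tip.

\subsection{Joins and buildings}

Every link is, in a unique way, the join of a round sphere and of irreducible factors that are not spheres \cite{Lyt}. A subset is \textbf{symmetric} if it contains all antipodes of its points.

\begin{thm}[Lytchak {\cite[Main Theorem]{Lyt}}]\label{thm:Lyt}
A finite-dimensional geodesically complete \textup{CAT(1)} space with a non-empty proper closed symmetric subset is a join or a spherical building.
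\end{thm}

\begin{cor}\label{cor:Lyt}
Let $Z$ be an irreducible join factor of a link, and not a building. A non-empty closed set $E\subseteq Z$ that contains the antipodes of its antipodes is all of $Z$.
\end{cor}

\begin{proof}
Let $E'$ be the set of antipodes of points of $E$. Both $E\cup E'$ and $E\cap E'$ are closed and symmetric. So $E\cup E'=Z$. A component of positive dimension then meets both sets, hence meets $E\cap E'$. So $E\cap E'=Z$.
\end{proof}

A wide link is irreducible and is not a building, so the corollary applies to it.

\begin{thm}[Charney--Lytchak \cite{CL}]\label{thm:CL}
Consider a \cat{} Euclidean complex of dimension $n\geq2$ in which every $(n-1)$-cell lies in at least two $n$-cells. If its links of positive dimension are connected and its $1$-dimensional links have diameter $\pi$, then it is a metric Euclidean building.
\end{thm}

\subsection{Duality}

The points dual to a given one form a closed $G$-invariant set. We need three facts.

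\begin{enumerate}[(D1)]
\item If $c(\infty)$ is dual to $c'(-\infty)$, there are lines $c_n$, times $t_n\to\infty$ and elements $g_n\in G$ with $c_n\to c$ and $g_nc_n(t_n+\cdot)\to c'$ \cite[Lemma~III.1.1]{Bal95}.
\item If $G$ satisfies the duality condition and some line bounds no flat half-plane, then $G$ contains a rank one isometry \cite[Theorem~III.3.4]{Bal95}.
\item If $G$ satisfies the duality condition, there is an integer $k$ such that every line lies in a $k$-flat, and such that the lines whose parallel set is a $k$-flat form a residual set (Ontaneda--Ricks \cite{OR}).
\end{enumerate}

\section{The Counting Lemma}\label{sec:count}

For a non-isolated point $p$ of a link, let $\val(p)$ be the number of isolated points of $\Sigma_p$ plus twice the number of its other components. Then $\val(p)\geq2$. We call $p$ a \textbf{cut point} if $\val(p)>2$, that is, if $\Sigma_p$ is disconnected and is not $S^0$. Cut points are vertices.

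\begin{Count}
Let $L$ be a connected link. Let $\chi,\chi^*\colon L\to\RR$ be continuous functions such that $\chi(v)\leq\chi^*(w)$ whenever $v,w$ are antipodal, with equality when $d(v,w)=\pi$. Then
\[
\mathcal E=\sum_{p}\big(\val(p)-2\big)\big(\chi(p)-\chi^*(p)\big)\geq0 .
\]
The inequality is strict if $L$ is wide and $\chi$ is not constant.
\end{Count}

The model is the incidence graph of a finite linear space with edges of length $\pi/3$. There $\mathcal E$ is a multiple of the number of lines minus the number of points. We shall reduce the general case to a graph of this kind. We may assume that $\chi$ is not constant.

\subsection{Classes and profiles}

Consider chains in $L$ whose steps have length exactly $\pi$. A \textbf{class} is the closure of the set of points reached from a given point by chains with an even number of steps. By (L1), the distance to a class is constant on every class. So the classes are the fibres of a map $\theta\colon L\to\Delta$ onto a connected metric space, and $d(y,O)=d(\theta y,O)$ for every class $O$.

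The points at distance $\pi$ from a point of $O$ lie in one class $\iota O$, and $\iota$ is an isometric involution of $\Delta$. The function $\chi$ descends to $\Delta$, and $\chi^*=\chi\circ\iota$. Since $\Delta$ is not a point, classes have empty interior. Prolonging or shortening a geodesic from $p$ to $y$ to length $\pi$ gives
\begin{equation}\label{eq:D}
|d(p,y)-\pi|\geq d(\theta y,\iota\theta p).
\end{equation}

The \textbf{profile} of a local geodesic $c\colon\RR\to L$ is $\theta\circ c$. It satisfies $\theta c(t+\pi)=\iota\theta c(t)$. By splicing geodesics we see that it is determined by any germ of $c$. Thus each direction has a profile, and antipodal directions have mutually reversed profiles. The members of a triple therefore share one even profile. At a cut point some triple meets two components, so all directions there share one even profile.

A profile $\gamma$ is \textbf{exact} if $d(\gamma(t),O)=\min\{|t-t'|:\gamma(t')=O\}$ for all $t$ and all classes $O$. For an integer $m\geq1$ put $\zeta(t)=\dist(t,\frac{2\pi}m\ZZ)$.

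\begin{lem}\label{lem:zigzag}
An exact profile $\gamma$ has discrete fibres. If it is even about $t_0$, then $\Delta$ is an interval $[0,\pi/m]$ and $\gamma(t)=\zeta(t-t_0)$. The involution $\iota$ is trivial if $m$ is even and is the flip if $m$ is odd.
\end{lem}

\begin{proof}
Let $Z$ be the fibre of a class $K$, and let $r$ be the largest distance from $K$ in $\Delta$. Each point of $Z$ is at distance $r$ from a time at which a farthest class occurs. So it borders a gap of $Z$ of length $2r$, and $Z$ is discrete.

Now let $K=\gamma(t_0)$, with $\gamma$ even about $t_0$. The only class at distance $s$ from $K$ is $\gamma(t_0+s)$, so $\Delta=[0,r]$. Exactness would fail at the midpoint of a gap shorter than $2r$. Hence $Z=t_0+2r\ZZ$. The rest follows from $\gamma(t+\pi)=\iota\gamma(t)$.
\end{proof}

\begin{lem}\label{lem:exact}
A local geodesic $c$ that is minimizing on an interval of length greater than $\pi$ has an exact profile.
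\end{lem}

\begin{proof}
By continuity and the symmetry $\iota$, it suffices to consider interior times $t$ of that interval near which $c$ stays in one open cell. Let $z=c(t)$, and let $\xi$ be a nearest point of a class $O$, at distance $r>0$. If $[z,\xi]$ starts along $c$, then $\theta c(t\pm r)=O$ for one choice of sign, as required.

Otherwise $[z,\xi]$ makes angles $\beta$ and $\pi-\beta$ with $c$, where $0<\beta<\pi$. For $w=c(t\pm\pi)$ we then have $d(w,\xi)<\pi+r$, so $d(w,\xi)=\pi-r$ by \eqref{eq:D}. By (L2), the segment $[z,\xi]$ spans lunes with both $c|_{[t-\pi,t]}$ and $c|_{[t,t+\pi]}$. Choose $a,b\in(0,\pi)$ with $a+b>\pi$ such that $c$ is minimizing on $[t-a,t+b]$. The broken geodesic from $c(t-a)$ to $c(t+b)$ through the point of $[z,\xi]$ at distance $\eps$ from $z$ has length
\[
a+b+\tfrac12\eps^2\sin^2\beta\,(\cot a+\cot b)+O(\eps^3).
\]
This is less than $a+b$ for small $\eps$, a contradiction.
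\end{proof}

\begin{lem}\label{lem:Psi}
Let $K$ be a class none of whose points belongs to a far pair. Let a connected open set $S\subseteq S^2$ be mapped to $L$ by a locally isometric embedding. There is a convex, positively homogeneous function $\Psi$ on $\RR^3$ with the following property. If a local geodesic $\gamma$ of $L$ follows a great circle $\bar\gamma$ in $S$ for some time, then $\cos d(\gamma(s),K)=\Psi(\bar\gamma(s))$ for all $s$.
\end{lem}

\begin{proof}
For $\xi\in K$ the function $\beta_\xi(y)=|y|\cos\angle(y,\xi)$ is concave on $C(L)$. A line missing the tip has ends $w,v$ with $d(w,v)=\pi$. Along it the largest slope of the $\beta_\xi$ is non-increasing. This slope starts at $-\cos\max_\xi d(w,\xi)$, which is $\cos d(w,\iota K)$ by the hypothesis on $K$, and it ends at $\cos d(v,K)$. These values agree. So the largest slope is constant, and it is attained by a function $\beta_\xi$ that is affine along the line.

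For $y$ in the cone over $S$ and $z\in\RR^3$, put
\[
\Psi_y(z)=\max_{\xi\in K}\,\big(\beta_\xi(y+tz)-\beta_\xi(y)\big)/t .
\]
This is independent of small $t>0$ and continuous in $y$. A concave function that is affine on a segment has the same directional derivatives at all interior points of the segment. Hence $\Psi_{y+\eps n}(z)\geq\Psi_y(z)-o(\eps)$ for every vector $n$. So $\Psi=\Psi_y$ does not depend on $y$, and it is then subadditive by its definition. Finally, let $\gamma(s_0)\in S$ and $|s-s_0|<\pi$. In the flat sector over $\gamma|_{[s_0,s]}$, the ray from $\gamma(s_0)$ in direction $\bar\gamma(s)$ is asymptotic to $\gamma(s)$. This gives the formula, which extends to all $s$ by periodicity.
\end{proof}

\subsection{Finding a cut point}

\begin{lem}\label{lem:cut}
Suppose that $L$ is wide or that $\mathcal E\neq0$. Then there are an odd integer $m$, an identification $\Delta=[0,\pi/m]$ and a cut point $u$ with the following properties.
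\begin{enumerate}[(i)]
\item Every geodesic from $u$ has profile $\zeta$, and no point of $K=\theta(u)$ belongs to a far pair.
\item If $L$ is wide, there is a minimizing geodesic $c$ of length greater than $\pi$ from a point $w\in\iota K$, with $c(\pi)=u$. The component of $\Sigma_u$ through which $c$ leaves $u$ contains no direction of a geodesic to $w$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that $L$ is not wide. Take a cut point $u$ with $\chi(u)\neq\chi^*(u)$. Its directions share an even profile $\gamma$, and $\theta(y)=\gamma(d(u,y))$ for all $y\in L$. So $\gamma$ is exact, and Lemma~\ref{lem:zigzag} gives (i). From now on $L$ is wide.

\emph{Step 1: the class $K$.} Let $f$ be the distance to the set $K_1$ where $\chi$ is maximal. All antipodes of points of $K_1$ lie in $\iota K_1$. So (L1) gives $f(\iota\theta\xi)\leq f(\theta w)$ whenever $\xi,w$ are antipodal. Choose $K$ with $f(\iota K)$ maximal. Then $f$ is maximal at every antipode of a point of $K$. A positive distance function is not locally constant, so no point of $K$ belongs to a far pair.

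Some $w\in\iota K$ does belong to a far pair. Otherwise $K\cup\iota K$ is symmetric, and by (L1) the distance to it takes equal values at antipodal points. That distance is then locally constant near a member of a far pair, so $K\cup\iota K$ has interior points, which is false. In particular $\iota K\neq K$.

\emph{Step 2: a triple.} Let $c$ be any minimizing geodesic of length greater than $\pi$ from a point $w\in\iota K$. Prolong it in both directions and put $u=c(\pi)\in K$. By Lemmas~\ref{lem:zigzag} and~\ref{lem:exact}, $d(c(-\eps),\iota K)=\eps$ for small $\eps>0$. Then \eqref{eq:D} gives $d(c(-\eps),u)=\pi-\eps$. So a second geodesic from $w$ to $u$ starts in the direction opposite to $c$. By (L2), the two directions from $u$ to $w$ are antipodal. Both are antipodal to the direction $e$ in which $c$ leaves $u$, because $c$ is minimizing. We have found a triple.

Hence $e$ is normal to the open cell $p$ containing $u$, and the profile of $c$ is even about $\pi$. By Lemma~\ref{lem:zigzag} this profile is $\zeta(t-\pi)$, with $m$ odd.

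\emph{Step 3: $u$ is a vertex.} Choose $w$ and $c$ so that $\dim p$ is maximal, and suppose that it is positive. Let $u_s$ be a short geodesic in $p$ with $u_0=u$. Let $v_s=\cos\delta\,u_s+\sin\delta\,e$, with $\delta$ small. For small $s$ the point $v_s$ is far from $w$. A minimizing geodesic from $w$ to $v_s$ is close to $u$ at time $\pi$. By maximality it is then in $p$, and by Step~2 it is orthogonal to $p$. So it leaves $u_s$ in direction $e$. Lemma~\ref{lem:Psi} now gives
\[
\Psi(\cos t\,u_s+\sin t\,e)=\cos\zeta(t)\quad\text{for all $t$ and all small $s$.}
\]
Since $m$ is odd, $\zeta$ is smooth at $\pi/2$. So $\Psi$ has at $e$ the two-sided derivative $\pm\sin(\pi/2m)\neq0$ along $u_s$, and this value does not depend on $s$. A subgradient of $\Psi$ at $e$ is then a linear form which is constant and non-zero on an arc of a great circle. This is absurd. So $u$ is a vertex, for every choice of $w$ and $c$.

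\emph{Step 4: $u$ is a cut point.} Fix a small $\delta$. Let $E\subseteq\Sigma_u$ be the open set of directions in which the point at distance $\delta$ from $u$ is far from $w$. A minimizing geodesic from $w$ to such a point passes through a vertex within $2\delta$ of $u$, hence through $u$. Its length is therefore $\pi+\delta$, so $E$ is also closed. It contains $e$ and no direction to $w$. Thus $\Sigma_u$ is disconnected and contains a triple, and (i) and (ii) follow.
\end{proof}

\subsection{Sheets}

We keep the situation of Lemma~\ref{lem:cut}. Call a geodesic or a direction \textbf{horizontal} if its profile is a translate of $\zeta$. Every point is within distance $\pi$ of $u$, so it lies on a horizontal geodesic. A \textbf{pole} is a point of $K\cup\iota K$ at which all directions are horizontal. Cut points are poles, since their directions share an even profile. If $p$ is a pole and $d(p,y)\leq\pi$, then $\theta(y)=\zeta_p(d(p,y))$, where $\zeta_p$ is $\zeta$ or $\pi/m-\zeta$.

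\begin{lem}\label{lem:sheet}
A geodesic $c$ leaving a pole $p$ in a non-isolated direction does not branch before time $\pi$.
\end{lem}

\begin{proof}
Let $z=c(t_0)$, $t_0<\pi$, be the first point at which the direction $q$ to $p$ has two antipodes $c_1,c_2$. By the first variation formula, the horizontal directions at $z$ are $q$ and its antipodes. If $d(c_1,c_2)<\pi$, replace $c_2$ by the end of a geodesic of length $\pi$ from $c_1$ through $c_2$. This direction is horizontal and is not $q$. So we may assume that $q,c_1,c_2$ is a triple. Then $\zeta_p$ is even about $t_0$. Hence $t_0\in\frac\pi m\ZZ$, and $\cot t_0\neq0$.

The links along $c$ before $z$ are suspensions, by (L2). So every normal direction to $c$ is tangent to a thin spherical strip around $c$, running from $p$ to $z$. In particular $q$ is not isolated, and any direction $b$ at a small angle $\alpha$ from $q$ points into such a strip. Near $p$ the strip is swept out by geodesics from $p$. So Lemma~\ref{lem:Psi} shows that, for small $|s|$, the profile of $b$ is $\zeta_p(\delta_\alpha(s))$. Here $\delta_\alpha(s)$ is the distance to $p$ in the model sphere:
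\[
\delta_\alpha(s)=t_0-s\cos\alpha+\tfrac12s^2\cot t_0\sin^2\alpha+O(s^3).
\]
Fix $b$ with $\alpha>0$. Applying (L1) three times around the triple gives a direction at an angle $\alpha'\leq\alpha$ from $q$ whose profile is the reverse of that of $b$. Hence $t_0-\delta_{\alpha'}(s)=\delta_\alpha(-s)-t_0$ for small $s>0$. The linear terms give $\alpha'=\alpha$. The quadratic terms then give $\cot t_0=0$, a contradiction.
\end{proof}

Let $A$ be a component of $\Sigma_p$ of positive dimension, where $p$ is a pole. Thin strips as above show that all geodesics from $p$ with direction in $A$ reach the same point $p^*$ at time $\pi$. By (L2) they form a suspension over $A$, which we call a \textbf{sheet}. The sheet minus $\{p,p^*\}$ is open in $L$, because geodesics from $p$ of length less than $\pi$ depend continuously on their ends. So the directions of arrival form a component of $\Sigma_{p^*}$. Either this is all of $\Sigma_{p^*}$, or $p^*$ is a cut point. In both cases $p^*$ is a pole.

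An isolated direction at a pole starts an arc of $1$-dimensional maximal cells, which ends at a cut point. There are finitely many poles and $L$ is connected. Hence $L$ is a union of such arcs and sheets.

\subsection{The count}

\begin{proof}[Proof of the Counting Lemma]
We may assume the situation of Lemma~\ref{lem:cut}. Let $\bar L\subseteq L$ be the graph formed by the arcs and by two opposite meridians of each sheet. If $L$ is wide, choose the meridians so that $\bar L$ contains $c|_{[0,\pi]}$. Take $P=\bar L\cap K$ and $Q=\bar L\cap\iota K$ as its vertices. Then $\bar L$ is bipartite, its edges have length $\pi/m$, and a vertex $y$ has valence $\val(y)$. Its non-backtracking paths are local geodesics of $L$. If it has $N$ edges, then
\[
\mathcal E=\big((N-2|P|)-(N-2|Q|)\big)\big(\chi(K)-\chi(\iota K)\big)=2(|Q|-|P|)\big(\chi(K)-\chi(\iota K)\big).
\]

We claim that $\val(l)\leq\val(p)$ whenever $p\in P$, $l\in Q$ and $d(p,l)=\pi$. This is clear unless $l$ is a cut point. In that case a point $y$ at small distance $\eps$ from $l$ satisfies $d(y,\iota K)=\eps$. So $d(y,p)=\pi-\eps$, by \eqref{eq:D} and Lemma~\ref{lem:cut}(i). Thus every edge at $l$ starts a geodesic to $p$. These geodesics lie in $\bar L$, and by (L2) they arrive along distinct edges. This proves the claim. If $L$ is wide, Lemma~\ref{lem:cut}(ii) makes the inequality strict for $(p,l)=(u,w)$.

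Choose a uniformly random edge, orient it from $P$ to $Q$, and continue it to a random non-backtracking path of $m$ edges. Each step preserves the uniform distribution on edges. As $m$ is odd, the path runs from some $p\in P$ to some $l\in Q$ with $d(p,l)=\pi$. The expectations of $1/\val(p)$ and $1/\val(l)$ are $|P|/N$ and $|Q|/N$. Hence $|Q|\geq|P|$, and the inequality is strict if $L$ is wide. If $L$ is not wide, the roles of $P$ and $Q$ can be exchanged, so $\mathcal E=0$.

Let $L$ be wide. The points at distance $\pi$ from $w$ lie in $K$, so $c(t)$ stays far from $w$ for $\pi<t\leq\pi+\pi/m$. By \eqref{eq:D}, $c$ is minimizing up to time $\pi+\pi/m$. For $0\leq s\leq t\leq\pi/m$ we get
\[
\chi(c(\pi+t))\leq\chi^*(c(s))=\chi(c(\pi+s)).
\]
So $\chi$ is non-increasing on $\Delta$. It is not constant, whence $\chi(K)>\chi(\iota K)$ and $\mathcal E>0$.
\end{proof}

\section{Invariant sets at infinity}\label{sec:angle}

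\subsection{Steady segments}

Fix a non-empty closed invariant set $M\subseteq\bd X$. For $v\in\Sigma_x$ put
\[
\psi(v)=\max_{\xi\in M}\cos\angle_x(v,\xi),\qquad \psi^*(v)=\max_{\xi\in M}\big(-\cos\angle_x(v,\xi)\big).
\]
Let $c^+(t)$ and $c^-(t)$ be the forward and backward directions of a geodesic $c$. The Busemann functions $b_\xi$ are convex, so for $s<t$
\[
\psi(c^+(s))\ \geq\ \max_{\xi\in M}\frac{b_\xi(c(s))-b_\xi(c(t))}{t-s}\ \geq\ \psi^*(c^-(t))\ \geq\ \psi(c^+(t)).
\]
By compactness of $M$, the middle term tends to the first as $t\to s$, and to the third as $s\to t$. We say that $c$ \textbf{jumps} at $t$ if the last inequality is strict. A segment is \textbf{steady} if the middle term is the same for all its subsegments. This holds exactly when $\psi$ at its start equals $\psi^*$ at its end. A limit of steady segments is steady.

\begin{proof}[Proof of the Constant Angle Theorem]
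We show that all segments are steady, by downward induction on $j$ in the following statement:
\begin{quote}
segments in open cells of dimension greater than $j$ are steady, and no geodesic jumps at a point of a cell of dimension at least $j$.
\end{quote}
A geodesic never jumps while it stays in one open cell, so the statement holds for $j=\dim X$. Assume it for some $j\geq1$. Segments in a non-maximal $j$-cell are limits of segments in a larger cell, so they are steady.

\emph{The local data.} Let $\tau$ be a non-maximal $(j-1)$-cell with link $L$. For $x\in\tau$ and a unit vector $(a,\rho)\in T_\tau\times(0,\infty)$, define functions on $L$ by
\[
\chi(e)=\psi(a+\rho e),\qquad\chi^*(e)=\psi^*(-a+\rho e).
\]
Then $\chi(v)\leq\chi^*(w)$ for antipodal $v,w$, and a strict inequality is a jump at $x$. Suppose that $d(v,w)=\pi$. Then the corresponding short segment through $x$ lies in the boundary of a flat half-space of the tangent cone. Its small translates into this half-space miss $\tau$ and the maximal $j$-cells, so they are steady. Hence $\chi(v)=\chi^*(w)$. Since limits of steady segments are steady, it will suffice to exclude jumps for almost all $(x,a,\rho)$, once segments in $j$-cells are known to be steady.

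\emph{The flux.} A $j$-cell $\sigma$ with facet $\tau$ corresponds to a vertex $p$ of $L$. Give the inward unit vectors $a+\rho p$ along $\tau$ the measure $\rho\,dx\,dv$, where $dv$ is the spherical measure, and put
\[
I(\sigma,\tau)=\int\big(\chi(p)-\chi^*(p)\big),\qquad I(\sigma)=\sum_\tau I(\sigma,\tau).
\]
By Santal\'o's formula, following a chord of $\sigma$ from one end to the other preserves this measure. So $I(\sigma)$ is the integral over all chords of $\psi$ at the start minus $\psi^*$ at the end. Hence $I(\sigma)\geq0$, with equality exactly when all segments in $\sigma$ are steady. Let $\mu$ be a Haar measure on $G$ and $\omega$ an invariant function on $j$-cells. Since $G$ is unimodular,
\begin{equation}\label{eq:flux}
\sum_{\sigma\bmod G}\frac{\omega(\sigma)I(\sigma)}{\mu(G_\sigma)}=\sum_{\tau\bmod G}\frac1{\mu(G_\tau)}\int\sum_{p\in\Lk\tau}\omega(p)\big(\chi(p)-\chi^*(p)\big).
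\end{equation}

\emph{Disconnected links.} Let $\omega$ be the indicator function of the maximal $j$-cells. These correspond to the isolated points $p$ of $L$. If $L$ is discrete, summing $\chi(p)\leq\chi^*(p')$ over all $p\neq p'$ shows that the integrand on the right is at most $0$. It vanishes only if there is no jump. If $L$ has a component $B$ of positive dimension, then $\chi$ and $\chi^*$ have the same range on $B$. So for $y\notin B$
\[
\chi(y)\leq\min_B\chi\leq\max_B\chi\leq\chi^*(y).
\]
Again the integrand is at most $0$. If it vanishes and $L$ is disconnected, these inequalities force $\chi$ and $\chi^*$ to equal one constant.

The left side of \eqref{eq:flux} is non-negative, so both sides vanish. Thus segments in all $j$-cells are steady, and there is no jump at $\tau$ when $L$ is disconnected.

\emph{Connected links.} Now let $\omega(p)=\val(p)-2$ on non-maximal $j$-cells, and $\omega=0$ on maximal ones. This depends only on the link of the cell. The left side of \eqref{eq:flux} is zero, and disconnected links contribute zero on the right, by the previous step. For connected $L$ the integrand is $\mathcal E$. By the Counting Lemma it is non-negative, and it is positive if there is a jump. So there are no jumps, and the induction is complete.
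\end{proof}

\subsection{Types}

Write $d(\eta,M)$ for the least Tits angle between $\eta$ and a point of $M$.

\begin{cor}\label{cor:types}
Let $M\subseteq\bd X$ be non-empty, closed and invariant.
\begin{enumerate}[(i)]
\item The minimum and the maximum of $\angle_x(\eta,\xi)$ over $\xi\in M$ are independent of $x$, and equal the corresponding Tits angles. In particular $d(v,M)$ is defined for every direction $v$.
\item If $v,w\in\Sigma_x$ are antipodal, then $d(v,M)=\pi-\max_{\xi\in M}\angle_x(w,\xi)$.
\item Parallel directions pointing into a convex Euclidean subset of $X$ have the same distance to $M$.
\item Orbit closures in $\bd X$ are minimal; we call them \textbf{types}. Every direction has a type, and the two quantities in (i) depend only on the type of $\eta$.
\item The group $G$ satisfies the duality condition.
\end{enumerate}
\end{cor}

\begin{proof}
Angles increase to the Tits angle along a ray to $\eta$. Steadiness of a line through this ray, in both orientations, gives (i). Item (ii) is the absence of jumps. Item (iii) is proved like the independence of $y$ in Lemma~\ref{lem:Psi}, with $-b_\xi$ in place of $\beta_\xi$.

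By (i), both quantities are continuous invariant functions of $\eta$, hence constant on orbit closures. If $\eta'\in\overline{G\eta}$, then $d(\eta,\overline{G\eta'})=d(\eta',\overline{G\eta'})=0$. This gives (iv).

For (v), let $c$ be a line. Choose $g_n\in G$ and $t_n\to\infty$ such that $g_nc(t_n+\cdot)$ converges to a line $c'$. Then $c'(-\infty)$ is dual to $c(\infty)$ and has the type of $c(-\infty)$. So every point of that type is dual to $c(\infty)$.
\end{proof}

\section{Non-minimal actions}\label{sec:split}

In this section and the next, $\tau$ is a cell whose link $L$ is wide. We fix $x\in\tau$ and a far pair $e_-,e_+\in L$, with $e_+$ interior to a maximal cell of positive dimension.

\begin{prop}\label{prop:split}
If $G$ is not minimal on $\bd X$, then $X$ is a product of two unbounded spaces.
\end{prop}

Let $A\neq\bd X$ be the type of $e_+$, and let $A_q\subseteq\Sigma_q$ be the set of directions of type $A$. By Corollary~\ref{cor:types}(ii), $A_q$ contains the antipodes of its antipodes. Corollary~\ref{cor:Lyt} then gives the following.
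\begin{quote}
$(*)$ If $Z$ is an irreducible factor of $\Sigma_q$ and not a building, then $A_q$ is invariant under replacing the $Z$-component of a direction by any other of the same length.
\end{quote}
In particular $L\subseteq A_x$. So the largest angle from a point of $A$ to $A$ is $\pi$, and every $A_q$ is symmetric. It follows that antipodal directions have the same distance to $A$, and that
\begin{equation}\label{eq:max}
\max_{v\in A_q}\angle(y,v)=\pi-d(y,A)\qquad(y\in\Sigma_q).
\end{equation}
If a ray of type $A$ and a ray with direction $y$ attain this bound, their angle is their Tits angle. They then span a flat sector.

An arc in $\Sigma_q$ from $v\in A_q$ to $y$ is now called \textbf{horizontal} if its length is $d(y,A)>0$.

\subsection{Persistence of the wide factor}

\begin{lem}\label{lem:persist}
Let $p\in\Sigma_q$, and suppose that $L$ is a join factor of the link of $p$ in $\Sigma_q$. Suppose that some flat sector at $q$ has $p$ as a side, contains a horizontal arc, and leaves $p$ in a direction with non-zero $L$-component. Then this factor comes from a join factor $L$ of $\Sigma_q$ orthogonal to $p$.
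\end{lem}

\begin{proof}
Decompose $\Sigma_q$ into a sphere and irreducible factors. If the conclusion fails, then $p$ has a non-zero component in some factor $Z$, and $L$ is a factor of the link of that component in $Z$. So $Z$ is not a building. By $(*)$, the $Z$-components of the two ends of a horizontal arc lie on one ray of $C(Z)$. The projection of the sector to $C(Z)$ is affine, so it has rank at most one. It is therefore radial near $p$, and its $L$-component there is zero. This contradicts the hypothesis.
\end{proof}

\subsection{The splitting at $x$}

\begin{lem}\label{lem:tangent}
Let $v\in A_x$ have non-zero $L$-component. Then the initial vector of every horizontal arc from $v$ lies in $T_\tau$.
\end{lem}

\begin{proof}
By $(*)$ we may assume that the arc lies in the hemisphere $S(T_\tau)*e_+$. Let $y,y_1$ be its points at small distances $t,2t$ from $v$. By Corollary~\ref{cor:types}(iv), some $y'$ of the type of $y$ is at distance $t$ from $e_+$, and some direction of the type of $y_1$ is at distance $t$ from $y'$. So $y$ and $y'$ are midpoints of horizontal arcs, in regions where $\Sigma_x$ is locally a round sphere. Their nearest points in $A_x$, namely $v$ and $e_+$, are therefore unique. Choose lines $c,c'$ through $x$ with forward directions $y,y'$, and with backward $L$-components along $e_-$. They cross $\tau$ widely.

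A line whose forward end is at distance in $(0,\pi)$ from $A$ makes a constant angle with a nearest point $\xi\in A$. So it bounds a flat half-plane containing rays to $\xi$. For $c'$, such a half-plane meets $\tau$ in a segment at angle $t+\pi/2$ from $y'$. For $c$, it meets $\tau$ in a segment at angle $t+t_1$ from $y$, where $t_1$ is the distance from $v$ to $S(T_\tau)$ along the great circle from $y$ through $v$. We must show that $t_1=\pi/2$. Suppose not.

The forward ends of $c$ and $c'$ have the same type, so each is dual to the backward end of the other line. By (D1) there are lines that follow one of them closely and later follow a translate of the other. We may choose either order. Take such a line, and a half-plane $H$ as above. Then $H$ meets two translates of $\tau$ in segments whose angles with $\partial H$ are close to $t+t_1$ and $t+\pi/2$. For the right order, the rays prolonging these segments meet at an interior point $q$ of $H$.

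Apply Lemma~\ref{lem:persist} at each point where one of the rays changes cell. It shows that the factor $L$ persists along each ray and stays orthogonal to it. The length of the $L$-component of the direction to $\xi$ is locally constant along each ray, hence constant. We obtain factors $L_1,L_2$ of $\Sigma_q$. In one of them this length is close to that of the $L$-component of $v$, and in the other it is as close to $1$ as we like. So $L_1$ and $L_2$ are not orthogonal, and hence they coincide. The projection of $H$ to $C(L_1)$ at $q$ then kills two independent directions, but is not zero. This is absurd.
\end{proof}

\begin{lem}\label{lem:UW}
There is an orthogonal splitting $T_\tau=U\oplus W$ with $W\neq0$ such that, for $\rho>0$, the direction $a+\rho e$ lies in $A_x$ if and only if $a\in U$.
\end{lem}

\begin{proof}
By $(*)$, the set $A_x$ is described by a closed cone $\hat A\subseteq T_\tau\times[0,\infty)$. By Lemma~\ref{lem:tangent}, near any point of $\hat A$ with $\rho>0$ the distance to $\hat A$ has zero $\rho$-derivative almost everywhere. So the part of $\hat A$ with $\rho>0$ is $U\times(0,\infty)$, for a closed cone $U$. We have $U=-U$ since $A_x$ is symmetric, and $U\neq T_\tau$ since $A\neq\bd X$.

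It remains to see that $U$ is convex. Let $y$ be close to $e_+$, at distance $t>0$ from $A$. Some $y'$ of the same type is at distance $t$ from $e_+$. Because $U$ is a cone, the horizontal arc from $e_+$ to $y'$ stays horizontal up to length $2t$. Some direction $y_1$, of the type of its end, is at distance $t$ from $y$ and at distance $2t$ from $A$. Every nearest point of $A_x$ to $y$ lies on the prolongation of $[y_1,y]$, so there is only one. By homogeneity, every point of $T_\tau$ has a unique nearest point in $U$. Motzkin's theorem shows that $U$ is convex, hence a subspace.
\end{proof}

Let $V$ be the set of directions $a+\rho e$ with $a\in U$ and $\rho>0$. For $v\in V$ and $w\in S(W)$, the arc from $v$ to $w$ is horizontal near $v$.

\subsection{The splitting of $X$}

\begin{lem}\label{lem:quarter}
Let $r,r'$ be rays from $x$ with directions in $V$ and in $S(W)$ respectively. Then they span a flat quarter-plane.
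\end{lem}

\begin{proof}
Write the direction of $r$ as $\cos\alpha\,e+\sin\alpha\,u$ with $u\in S(U)$, omitting $u$ if $U=0$. We claim that each compact part of $r'$ lies in a convex product $B\times J\times r'$. Here $B$ is a small ball about the tip of $C(L)$, which is a local factor of $X$, and $J$ is a short segment centred on $r'$ and parallel to $u$ at $x$. By Corollary~\ref{cor:types}(iii), directions in such a product have the same distance to $A$ as at $x$.

We only need to continue the product past a point $q$ where $r'$ changes cell. Let $p,p'$ be the backward and forward directions of $r'$ there. By Lemma~\ref{lem:persist}, $L$ is a factor of $\Sigma_q$ orthogonal to $p$, hence to $p'$. For $e'\in L$ and small $t$, the direction $y=\cos t\,e'+\sin t\,p'$ has an antipode $\cos t\,e''+\sin t\,p$. So $d(y,A)=t$. The directions $v_\beta=\cos\beta\,e\pm\sin\beta\,u$ have type $A$, so $t\leq\angle(y,v_\beta)\leq\pi-t$ by \eqref{eq:max}. Take $e'=e$, then take $e'$ antipodal to $e$, and let $\beta\to0$. We obtain $\angle(p',\pm u)=\pi/2$. So the product continues past $q$.

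Now suppose that $r$ and $[x,q]\subset r'$ span a flat half-strip, with second infinite side $r_q$. In the product, let $v^-$ be opposite to the direction of $r_q$, and put $y=\cos t\,v^-+\sin t\,p'$ with $t$ small. Then $d(y,A)=t$, and $y$ makes the angle $\pi-t$ with $r_q$. By the remark after \eqref{eq:max}, $r_q$ bounds a flat sector containing the direction $p'$. This sector contains $r'$ up to its next change of cell. By (L4), the half-strip widens up to that point. The lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
Let $Y$ and $Q$ be the unions of the rays from $x$ with direction in $V$ and in $S(W)$ respectively. By Lemma~\ref{lem:quarter}, $Q$ is the intersection of the cross-sections at $x$ of the parallel sets of the lines through $x$ in $Y$. So $Q$ is convex. For $y\in Y$ on such a line, we get a parallel copy $Q_y=\{[y,q]:q\in Q\}$ of $Q$ through $y$.

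Let $y,y'\in Y$. The functions $q\mapsto d([y,q],[y',q])$ and $q\mapsto d([y,q],Q_{y'})$ are convex and bounded. As $Q$ is a union of lines through $x$, both are constant. Both equal $d(y,y')$ at $x$, because $y$ and $y'$ lie in the same cross-section of each of these lines. By the Sandwich Lemma \cite[II.2.12]{BH}, $(y,q)\mapsto[y,q]$ is an isometric embedding of $Y\times Q$.

Its image contains every ray from $x$ whose direction is close to $e_+$. Indeed, write that direction as $\cos t\,v+\sin t\,w$ with $v\in V$ and $w\in S(W)$, and assume $t>0$. The ray spans a flat sector with the ray to a nearest point of $A$, whose direction is $v$. By \eqref{eq:max} it also spans one with any opposite ray. The two sectors form a half-plane, which is spanned by a line of $Y$ and a ray of $Q$.

So the image contains arbitrarily large balls of $X$, centred far out on a ray with direction $e_+$. Translate these centres into a compact set and pass to the limit. We find that $X$ is isometric to a product $Y_\infty\times Q$, and both factors contain lines.
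\end{proof}

\section{Minimal actions}\label{sec:min}

We keep $\tau$, $L$ and $e_\pm$ as in Section~\ref{sec:split}.

\begin{prop}\label{prop:min}
If $G$ is minimal on $\bd X$, then $G$ contains a rank one isometry.
\end{prop}

By minimality, any two boundary points are dual. So (D1) applies to any two lines, and a residual set of lines have dense forward and backward orbits modulo $G$. By (D2), it suffices to show that the integer $k$ of (D3) is $1$. We assume that $k\geq2$ and seek a contradiction.

\subsection{Regular geodesics}

\begin{lem}\label{lem:reg}
There is a non-empty open set $\Omega\subset X\times X$ such that, for $(a,b)\in\Omega$, any two $k$-flats containing $[a,b]$ agree near $a$.
\end{lem}

\begin{proof}
Take a line $c$ with dense forward and backward orbits whose parallel set is a $k$-flat $F$. For some $r>0$, there are points $a=c(-s)$ and $b=c(t)$, with $s,t$ arbitrarily large, whose $r$-balls lie in open maximal cells. On the product of these two balls, of dimension $N$ say, the distance function $d$ is convex and $C^1$. It is also semi-algebraic, being a minimum of lengths over finitely many chains of cells. Let $E$ be the space of pairs $(\dot a,\dot b)$ of vectors tangent to $F$ whose components normal to $c$ agree. It has dimension $k+1$.

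Suppose that $\nabla d$ takes the same value at $(a,b)$ and at $(a+\dot a,b+\dot b)$, where $(\dot a,\dot b)\perp E$ has norm $r/2$. The four points form a quadrilateral with four right angles, hence a flat rectangle. By (L4), the components of $\dot a$ and $\dot b$ tangent to $F$ agree. They are also opposite, so they vanish, and the rectangle is perpendicular to $F$. If this happened for arbitrarily large $s$ and $t$, the limit would be a strip along $c$ outside $F$.

So it does not happen for some $a,b$. Restrict $d$, minus its linearization, to the ball of radius $r/2$ in $(a,b)+E^\perp$. This function is larger on the boundary than at the centre. Its gradient therefore covers an open subset of $E^\perp$, and the image of $\nabla d$ has dimension at least $N-k-1$. Since $\nabla d$ is continuous and semi-algebraic, it is smooth of rank at least $N-k-1$ on some non-empty open set $\Omega$. For $(a,b)\in\Omega$, the space $E$ of any $k$-flat through $[a,b]$ lies in the kernel of the Hessian, so it equals that kernel. This determines the flat near $a$.
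\end{proof}

We may take $\Omega$ to be a product of two balls of radius $2\delta$. Let $\Omega'$ be the product of the concentric balls of radius $\delta$. A ray or line is \textbf{regular} if it contains a pair from $G\Omega$, and \textbf{very regular} if it contains a pair from $G\Omega'$.

\subsection{A space of flats}

From now on a \textbf{flat} is an isometric embedding $F\colon\RR^k\to X$. Its \textbf{axis} is its restriction to the first coordinate line. Let $\FF$ be the closure of the set of flats with regular axis. Regular lines are dense, so every line is the axis of some $F\in\FF$.

The preimages of open cells cut $\RR^k$ into a locally finite family of convex \textbf{pieces}. The affine spans of the facets of the $k$-dimensional pieces are the \textbf{singular hyperplanes} of $F$. There are countably many of them.

Suppose that a flat $F'$ contains a regular ray of $F$. By Lemma~\ref{lem:reg}, the convex set $F^{-1}(F'(\RR^k))$ contains the open ray in its interior. Geodesics do not branch inside open cells. Hence this set is a union of closed $k$-dimensional pieces, and it includes every such piece met by the open ray. In particular, if the axis of $F$ is regular and is parallel to no singular hyperplane, then no other $k$-flat contains it. We call such an $F$ \textbf{determined}.

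Small rotations show that determined flats are dense in $\FF$. If the axes of flats $F_n$ converge to the axis of a determined flat $F$, then $F_n\to F$ up to rotations and reflections fixing the axis. So (D1) gives the following.
\begin{quote}
$(**)$ Given $F_1,F_2\in\FF$, there are flats in $\FF$ which are as close as we like to $F_1$ near the origin, and to a translate of $F_2$ far along the positive axis, up to an orthogonal map fixing the axis.
\end{quote}

\begin{lem}\label{lem:good}
The set $\FF$ is invariant under precomposition with isometries of $\RR^k$. A dense set of $F\in\FF$ are \textbf{good}: from every point of $\RR^k$, the rays in a dense set of directions are regular.
\end{lem}

\begin{proof}
By $(**)$, the flats whose positive axis is very regular form a dense open subset of $\FF$. Translating such a flat by less than $\delta$ leaves its axis regular. So $\FF$ is invariant under small translations, hence under all of them. The axis also stays regular under rotations about a point of the pair in $G\Omega'$, through an angle less than a fixed constant. Composing with translations, we see that $\FF$ is invariant under small rotations about the origin. It is invariant under reflections fixing the axis, hence under all isometries.

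By Baire's theorem, a dense set of $F\in\FF$ have a dense set of very regular rays. A ray parallel to one of these, and starting within $\delta$ of its origin, is regular.
\end{proof}

In particular, every flat containing a regular ray belongs to $\FF$.

\subsection{Wide crossings extend}

Suppose that a line of $F$ crosses $\tau$ widely at $F(z)$. All nearby parallel lines do too. So near $z$ the convex set $F^{-1}(\tau)$ is a hyperplane $h$, which bounds two half-spaces $H_\pm$. At $F(z)$ the unit normals into $H_\pm$ have the form $\pm b+\rho f_\pm$, where $f_-,f_+\in L$ are far. We call $|b|$ the \textbf{slant} of the crossing. Nearby flats have nearby crossings.

\begin{lem}\label{lem:wall}
Let $F\in\FF$ cross $\tau$ as above, and let $f\in L$ be far from $f_-$. Then some $F'\in\FF$ agrees with $F$ on all of $H_-$, and has the normal $b+\rho f$ into $H_+$ at $F(z)$.
\end{lem}

\begin{proof}
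The statement passes to limits, so we may assume that $F$ is good. By compactness it suffices to make $F'$ agree with $F$ on a given half-ball $C\subset H_-$ centred at $z$. Let $\mathcal H$ be the finite set of hyperplanes, other than $h$, spanned by facets of pieces that meet $C$.

Choose a line $\ell\subseteq h$ through $z$ which crosses every singular hyperplane not parallel to $h$. Choose $z'\in\ell$ on no singular hyperplane other than $h$. Take it so far away that the open ray from $z'$ through $z$ crosses all members of $\mathcal H$ not parallel to $h$. Small open half-balls of $H_-$ at $z$ and at $z'$ each lie in a single piece.

Take a regular ray from $z$ into $H_-$ that meets the half-ball at $z'$. Prolong it through $F(z)$ with normal component along $f$, and let $F_1$ be a flat containing the resulting line. Then $F_1$ contains both half-balls. It is conical at $F(z)$, so it has the required germ there.

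Next take a regular ray from $z'$ into $H_-$, so close in direction to $[z',z]$ that it meets the half-ball at $z$ and crosses every member of $\mathcal H$. Prolong it through $F(z')$ inside $F_1$, and let $F'$ be a flat containing the resulting line. No member of $\mathcal H$ supports the convex set $F^{-1}(F'(\RR^k))$, so this set contains $C$. Also $F'$ and $F_1$ agree near $F(z')$. By convexity, their intersection contains a thin cone at $F(z)$ around the segment to $F(z')$. This cone meets both sides of $h$, so $F'$ and $F_1$ have the same germ at $F(z)$.
\end{proof}

Half-flats with a common boundary lie in its parallel set. So the angle between two of them is constant along that boundary.

Fix a geodesic arc $J\subset L$ around $e_+$, of length $2\lambda<\pi/2$, all of whose points are far from all points near $e_-$.

\begin{lem}\label{lem:slant}
In the situation of Lemma~\ref{lem:wall}, let $f_-$ be near $e_-$. At every point of $F(h)$, the component of the unit normal to $h$ that is tangent to the open cell through that point has length at most $|b|$.
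\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:wall} to the two ends and the midpoint of $J$. At the given point, the normals of the three resulting half-flats are antipodal to the normal into $H_-$. By (L3) they all have the tangential component in question. Let $\rho'$ be the length of their normal components and put $\kappa=\rho/\rho'$. The angles between the half-flats are constant. Hence the angles $\phi,\phi,\phi'$ between the normal components satisfy
\[
\sin(\phi/2)=\kappa\sin(\lambda/2),\qquad\sin(\phi'/2)=\kappa\sin\lambda .
\]
These equations force $\phi<\pi/2$. The triangle inequality then gives $\sin(\phi'/2)\leq\sin\phi$, that is, $\cos^2(\lambda/2)\leq1-\kappa^2\sin^2(\lambda/2)$. So $\kappa\leq1$.
\end{proof}

\subsection{Two crossings}

\begin{proof}[Proof of Proposition~\ref{prop:min}]
Let $F_0\in\FF$ have as its axis a line through $x$ with directions $e_\pm$. It crosses $\tau$ with slant $0$, along the hyperplane orthogonal to the axis. By Lemma~\ref{lem:good}, we may rotate $F_0$ through $\pi/4$ and stay in $\FF$. Apply $(**)$ to $F_0$ and to this rotated flat. For every $\eps>0$ we obtain $F\in\FF$ with two wide crossings of translates of $\tau$. Both have slant less than $\eps$, and both have normal components close to the translates of $e_\pm$. The first is along a hyperplane $h'$ with normal $n'$. The second is along a hyperplane $h$ with normal $n$, and $\la n,n'\ra$ is close to $1/\sqrt2$. The first crossing takes place in the interior of the half-space $H_-$ of the second.

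Let $N$ bound the number of cells through a point of $X$. Apply Lemma~\ref{lem:wall} at the second crossing to $N+1$ equally spaced points of $J$. We obtain flats $F_1,\dots,F_{N+1}\in\FF$ that agree with $F$ on $H_-$. The angles between the half-flats $F_i(H_+)$ lie in $[\Delta_0,\pi)$, where $\Delta_0>0$ does not depend on $\eps$. Each $F_i$ has the first crossing, so Lemma~\ref{lem:slant} applies along all of $F_i(h')$.

Choose $y\in h\cap h'$, and a point $z\in h'$ close to $y$ in the interior of $H_+$. Two of the points $F_i(z)$, say $F_1(z)$ and $F_2(z)$, lie in the same open cell. So the chord between them is tangent to that cell. Near $F(y)$, the half-flats $F_1(H_+)$ and $F_2(H_+)$ span a Euclidean wedge, of angle $\Delta_1\geq\Delta_0$. In this wedge, the inner product of the unit direction of the chord with the vector $n'$ of $F_1$ is $-\la n,n'\ra\sin(\Delta_1/2)$. By Lemma~\ref{lem:slant},
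\[
\la n,n'\ra\sin(\Delta_0/2)<\eps .
\]
This is false for small $\eps$.
\end{proof}

\section{Rank rigidity and applications}\label{sec:final}

\subsection{Proof of Rank Rigidity}

\begin{proof}[Proof of Theorem~\ref{A}]
If some cell has a wide link, apply Proposition~\ref{prop:split} or Proposition~\ref{prop:min}. Otherwise every non-empty link of a cell is discrete, or is connected of diameter $\pi$. Induction on links shows that all maximal cells then have the same dimension. If it is at least $2$, then $X$ is a Euclidean building by Theorem~\ref{thm:CL}. If it is $1$, then $X$ is a tree, and $G$ has a rank one element by (D2) and Corollary~\ref{cor:types}(v).
\end{proof}

\subsection{Duality, closing and lattices}

\begin{proof}[Proof of Corollary~\ref{B}]
The duality condition is Corollary~\ref{cor:types}(v). Products of unbounded spaces and Euclidean buildings of dimension at least $2$ have Tits diameter $\pi$. The two ends of a rank one axis are at Tits distance greater than $\pi$. So the rest follows from Theorem~\ref{A}.
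\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
The group $\Aut(X)$ is unimodular because it has a lattice $\Gamma$. By the proof of Theorem~\ref{A}, it is minimal on $\bd X$ and has a rank one element. The space $X$ has no Euclidean factor. So $\Gamma$ has full limit set and no fixed point at infinity, by \cite[Theorem~2.4 and Proposition~2.9]{CM}. By \cite[Lemma~7.5]{CS}, a group with these two properties has a rank one element as soon as the proper space $X$ admits a rank one isometry.
\end{proof}

\subsection{Improper actions}

The example uses infinite linear spaces, for which the count of Section~\ref{sec:count} is not available.

\begin{proof}[Proof of Theorem~\ref{D}]
Let $\mathbf k\subset\mathbf K$ be the algebraic closures of $\QQ$ and $\QQ(t)$. As $\mathbf k^*$ is divisible, we can write $\mathbf K^*=\mathbf k^*\times C$. The groups $C$ and $(\mathbf k,+)$ are $\QQ$-vector spaces of countably infinite dimension, so they are isomorphic. Regard $\mathbf K$ as an affine space over $\mathbf k$. The group $H=\mathbf K\rtimes C$ acts simply transitively on incident point--line pairs, with point stabilizer $C$ and line stabilizer $\mathbf k$.

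Form a triangle of groups with trivial face group and with vertex groups $H_i=H$, $i\in\ZZ/3$, by identifying $C\leq H_i$ with $\mathbf k\leq H_{i+1}$. The incidence graph of points and lines has girth $6$. So this triangle of groups develops to a \cat{} complex $X$ of equilateral triangles, with an action of a group $G$ that is transitive on triangles \cite[II.12.28]{BH}. Orient each edge from type $i$ to type $i+1$. It is then a point in the link of its origin and a line in the link of its end.

There are no free faces, so $X$ is geodesically complete. The action is cocompact, so there is no proper invariant closed convex set. A vertex group fixes no direction, so $G$ fixes no point at infinity. Disjoint lines are at distance $4\pi/3$ in a link, so $X$ is neither a product nor a building.

The oriented edges of a triangle define three parallel vector fields on it. For a direction $v$, let $\vartheta(v)\in[0,\pi/3]$ be its angle with the nearest of them. Along a geodesic, $\vartheta$ can change only at vertices. Let $w,v$ be the backward and forward directions at a vertex. Any two points of the affine space lie on a line, so
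\[
\pi\leq d(w,v)\leq\vartheta(w)+\vartheta(v)+2\pi/3 .
\]
The incoming value of $\vartheta$ is $\pi/3-\vartheta(w)$. Hence $\vartheta$ never decreases, and it is constant along an axis $c$ of any $g\in G$.

Suppose that $0<\vartheta<\pi/3$. Equality holds above at each vertex of $c$, and it provides a flat half-disc on the side of the nearest vector field. So $c$ bounds a $g$-invariant flat strip on that side. The other side of the strip is an axis with the same $\vartheta$, and its preferred side faces outwards. By completeness the strip widens to a half-plane.

Otherwise $c$ is an edge path, which we may assume follows the orientation. At each vertex its backward direction is a line $l$ and its forward direction is a point $p\notin l$. A triangle on the incoming edge is a point $q\in l$. The path $l,q,qp,p$ continues it to a triangle on the outgoing edge, and distinct triangles have distinct continuations. So any triangle on the first edge of a segment of $c$ starts a flat strip along that segment. Its other side is a segment of the same kind. Starting there with a different triangle widens the strip, and we can repeat this indefinitely.

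In both cases, arbitrarily long segments of $c$ are sides of arbitrarily wide flat rectangles. So $g$ is not contracting.
\end{proof}

\end{document}
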